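\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Thom}{\mathcal{T}_{\mathrm{hom}}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{questions}[thm]{Questions}
\numberwithin{equation}{section}

\title{On Denjoy's Theorem for Quasiperiodically Forced Circle Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the classification of J\"ager and Stark, a quasiperiodically forced circle homeomorphism without invariant strips is either semi-conjugate to an irrational translation (the regular case) or has unbounded deviations and is transitive (the irregular case). It has remained open whether smoothness improves these conclusions to minimality, as it does in Denjoy's Theorem. We show that the answer depends on arithmetic. For a residual set of rotation vectors, every $C^2$ system is minimal. For every Diophantine forcing frequency and every fibrewise rotation number there are non-minimal $C^\infty$ systems, both regular and irregular. The same construction gives, for every $d\ge2$ and almost every translation of $\T^d$, a $C^\infty$ diffeomorphism which is semi-conjugate to this translation and has a wandering domain.
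\end{abstract}

\section{Introduction}

The topological theory of circle homeomorphisms with irrational rotation number rests on two classical results (see \cite{KH}):
\begin{itemize}
\item Such a map is semi-conjugate to the corresponding rotation (Poincar\'e).
\item If it is a diffeomorphism whose derivative has bounded variation, then it is minimal, and the semi-conjugacy is a conjugacy (Denjoy).
\end{itemize}
It has long been asked what remains of the second statement on $\T^d$. McSwiggen \cite{M93,M95} constructed diffeomorphisms of class $C^{d+1-\epsilon}$ which are semi-conjugate to a minimal translation and have wandering domains; see also \cite{PS}. Such domains cannot be too round \cite{NS,Na,Me}. As far as we know, it has been open since the work of Norton and Sullivan \cite{NS} whether they can occur at all for $C^3$ diffeomorphisms of $\T^2$. The smooth and analytic non-linearizable examples in \cite{WZ,WY} are minimal, and they come from the Anosov--Katok method, which produces Liouville rotation vectors.

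Between dimensions one and two lies the class $\Thom$ of \emph{quasiperiodically forced circle homeomorphisms}. These are the homeomorphisms
\[
T:\T^2\to\T^2,\qquad(\theta,y)\mapsto(\theta+\omega,T_\theta(y)),
\]
which are homotopic to the identity and have $\omega$ irrational. Each has a fibrewise rotation number $\rho_T$ \cite{He}, and is called \emph{regular} if its orbits stay at bounded distance from the rotation by $\rho_T$. J\"ager and Stark \cite{JS} proved that a regular system has an invariant strip or is semi-conjugate to an irrational translation, and that an irregular system is transitive. J\"ager and Keller \cite{JK} showed that $C^2$ systems without invariant strips are transitive. B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} then found transitive non-minimal systems without invariant strips in both cases, with $C^1$ fibre maps. They left open whether $C^2$ smoothness forces minimality, which would complete the classification by an analogue of Denjoy's Theorem.

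We settle this question, and the method also applies to the problem of wandering domains.
\begin{itemize}
\item For a residual set of vectors $(\omega,\rho_T)$, every $C^2$ diffeomorphism in $\Thom$ is minimal (Theorem \ref{generic}). For these vectors both halves of the classification in \cite{JS} are improved.
\item If $\omega$ is Diophantine, then for every $\rho$ there are non-minimal $C^\infty$ diffeomorphisms in $\Thom$ with $\rho_T=\rho$, both regular (Theorem \ref{regular}) and irregular (Theorem \ref{irregular}). In particular Denjoy's Theorem fails in class $C^\infty$ for almost every rotation vector.
\item For $d\ge2$ and all $\alpha$ outside a set of Hausdorff dimension zero, there is a $C^\infty$ diffeomorphism of $\T^d$ which is semi-conjugate to the translation by $\alpha$ and has a wandering domain (Theorem \ref{wandering}).
\end{itemize}
We do not obtain analytic or projective examples, and we do not control all the fibres of the semi-conjugacy; see Questions \ref{questions}.

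As in the method of Anosov and Katok \cite{AK}, the examples are limits of conjugates $g_nRg_n^{-1}$ of a translation $R$. However, $R$ stays fixed, and the role of Liouville approximation is taken over by contraction. Where $g_n$ contracts one direction very strongly, a shear in this direction is a $C^\infty$-small perturbation. We call such a place a \emph{neck}. Commutators of these shears produce a contraction by the factor $1/2$ on a tiny set. An orbit which passes through the necks many times accumulates these factors, and so creates far stronger necks for the next stage. Using commutators to localize supports is a standard device in the theory of homeomorphism groups \cite{Ep}. The amplification of small perturbations to large changes of a return map is familiar from homoclinic bifurcations, see for instance \cite{Tu}.

Section \ref{prelim} sets up the tools, and Section \ref{secgeneric} contains the positive result. The non-fibred examples are the simplest and come next, in Section \ref{secwandering}. Sections \ref{secregular} and \ref{secirregular} treat the regular and the irregular case.

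\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $\|x\|$ be the distance from $x\in\R^d$ to $\Z^d$. We call $\alpha\in\R^d$ \emph{non-Liouville} if $\|q\alpha\|\ge cq^{-\nu}$ for some $c,\nu>0$ and all $q\ge1$. For $d=1$ these are the Diophantine numbers. The remaining vectors form a set of Hausdorff dimension zero.

Products of maps are compositions. We write $R$ for the translation by $\alpha$, where $\alpha=(\omega,\rho)$ in the forced setting, and put
\[
\partial G:=R^{-1}GRG^{-1},\qquad\text{so that}\qquad GRG^{-1}=R\,\partial G .
\]
All maps we construct come with an evident lift, and our identities hold for these lifts. The \emph{displacement} $|G|$ is the uniform distance between the lift of $G$ and the identity. A map of $\T^2$ is \emph{fibred} if it preserves $\theta$. If $I$ is an interval centred at $0$, then $tI$ is its dilate.

We fix smooth functions $\beta,s:\R\to[0,1]$. The first equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. The second equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

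\subsection{Rotation Numbers and Bounded Deviations}

If $\widehat T$ is a lift of $T\in\Thom$, then $(\widehat T^k_\theta(y)-y)/k$ converges uniformly to a constant $\rho$ \cite{He}, and $\rho_T=\rho\bmod1$. For each $k$ the limit lies between the extreme values of this quotient. Hence $\rho_T$ is continuous under uniform convergence in $\Thom$. The map $T$ is \emph{regular} if the deviations $\widehat T^k_\theta(y)-y-k\rho$ are bounded in $k,\theta,y$, and \emph{irregular} otherwise.

Invariant strips are the compact invariant sets which take the place of periodic orbits \cite{JS}. We need only the following facts about them.

\begin{thm}[\cite{JS,JK}]\label{known}
Let $T\in\Thom$.
\begin{enumerate}
\item[(a)] If $T$ has an invariant strip, then $T$ is regular and $1,\omega,\rho_T$ are rationally dependent.
\item[(b)] If $T$ is regular and $1,\omega,\rho_T$ are rationally independent, then $T$ is semi-conjugate to the translation by $(\omega,\rho_T)$ through a fibred map.
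\item[(c)] If $T$ is irregular, or if it is a $C^2$ diffeomorphism without invariant strips, then it is transitive.
\end{enumerate}
\end{thm}

\subsection{Moves}

Fix an increasing $C^\infty$ diffeomorphism $p$ of $\R$ which is supported in $(-1,1)$ and satisfies $p(y)=y/2$ for $|y|\le0.9$. Let $p_{\lambda,x}(y)=x+\lambda p((y-x)/\lambda)$ for $\lambda>0$, and $p_{0,x}=\id$.

\begin{definition}[Moves]
The \emph{move} with scale $\lambda$, position $x$ and amplitude $\xi$ is
\[
M_\lambda(x,\xi):=p_{\lambda,x+\xi}\,p_{\lambda,x-\xi}^{-1}.
\]
Scales are always powers of two. The move is supported in its \emph{range} $(x-|\xi|-\lambda,x+|\xi|+\lambda)$. To \emph{fade} a move is to multiply its amplitude by a factor in $[0,1]$. A \emph{word} is a product of moves, together with its factorization.
\end{definition}

Moves with short range also act on the circle. The following properties are immediate.
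\begin{enumerate}
\item[(M1)] $M_\lambda(x,0)=\id$ and $M_\lambda(x,\xi)^{-1}=M_\lambda(x,-\xi)$. The value $M_\lambda(x,\xi)(y)$ is Lipschitz in $(x,\xi,y)$, with a constant independent of $\lambda$.
\item[(M2)] If $|\xi|\le\lambda/8$, then $M_\lambda(x,\xi)(y)=y+\xi$ for $|y-x|\le\lambda/8$.
\item[(M3)] If $\lambda\le\sigma$, then $M_\lambda(y_0-\sigma,\sigma)=p_{\lambda,y_0}$ on $(y_0-\sigma,y_0+\sigma)$.
\end{enumerate}

\begin{lem}[Pushing a Point]\label{push}
Let $V$ be an interval of length at most $1$, and let $y,y'\in V$ be at distance at least $\delta$ from its ends. There is a family of words $\Phi_c$, $c\in[0,1]$, of $O(\log\frac1\delta)$ moves with ranges in $V$ and scales at least $\delta/4$, such that $\Phi_0=\id$, $\Phi_1(y)=y'$, and each $\Phi_c$ is a translation on $[y-\frac\delta{32},y+\frac\delta{32}]$. Only the amplitudes depend on $c$. Their $r$-th derivatives in $c$, and that of $\Phi_c(y)$, are $O_r(\log^r\frac1\delta)$.
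\end{lem}

\begin{proof}
Put $x_0=y$. Given $x_i$, at distance $d_i\ge\delta$ from the ends of $V$, let $\lambda_i$ be the power of two in $(d_i/4,d_i/2]$. Obtain $x_{i+1}$ by advancing $\lambda_i/8$ towards $y'$, stopping at $y'$ if it is reached. Each full step has length at least $d_i/32$, so $x_k=y'$ for some $k=O(\log\frac1\delta)$. Apply successively the moves $M_{\lambda_i}\big(x_i,s(kc-i)(x_{i+1}-x_i)\big)$, $0\le i<k$, and use (M2).
\end{proof}

\subsection{Necks}

Our constructions run through stages $n\ge n_0$ and use the numbers
\[
Q_n=2^{\kappa^n},\qquad K_n=Q_{n-1},\qquad \eta_n=1/Q_{n+2}.
\]
In the step from $n$ to $n+1$, a number is \emph{moderate} if it is at most $Q_n^C$. A smooth function is \emph{tame} if its $C^r$ norm is at most $Q_n^{C_r}$ for every $r$. These exponents, and the constants in $O(\cdot)$, may depend on $\alpha$, but not on $n$ or $\kappa$. Tameness is preserved by composition of two functions, by sums of moderately many terms, and by products of moderately many factors with values in $[0,1]$.

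Only finitely many exponents have to be compared with $\kappa$. We choose the integer $\kappa$ larger than all of these, and then choose $n_0$ large. Thus the moderate numbers we meet are much smaller than $Q_{n+1}$, while $Q_{n+3}$ is negligible against $2^{K_n}$.

At stage $n$ we are given a power of two $\sigma=\sigma_n\in[1/Q_n,1/100]$. Single out one coordinate $y$, the \emph{direction}, and denote the others by $u$. Let $U$ be an open cube in $u$-space, centred at $0$ and of side at least $1/Q_n$. A \emph{type} is either $\lambda=0$ or a power of two $\lambda\in[2^{-K_n},\sigma/2]$. A \emph{label} consists of a direction, a centre $y_0$ and a type. With a label we associate the maps
\[
D=p_{\sigma,y_0},\qquad P=D^{K_n}p_{\lambda,y_0}^{-1},
\]
acting on the coordinate $y$. We call $\{|y-y_0|\le0.9\sigma\}$ the \emph{core} and $\{|y-y_0|\le\eta_n\}$ the \emph{window}. Note that $D^{K_n}$ maps the core affinely into the middle half of the window.

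\begin{definition}[Necks, Stocks]
A diffeomorphism $g$ has a \emph{neck} over $U$ at time $j$, with a given label, if on $U\times\text{window}$
\begin{equation}\label{neck}
gR^jP^{-1}(u,y)=\big(u+u_1,\;y_1+\mu(y-y_0)\big)
\end{equation}
for constants $u_1,y_1$ and $\mu\in[4^{-K_{n-1}},1]$. A \emph{stock} is a sequence of necks at increasing times whose labels run $Q_{n-1}$ times through a given list.
\end{definition}

Any sequence of fewer than $Q_{n-1}$ labels from the list occurs as a subsequence of the stock, even after its first or its last run has been set aside. Necks of the run set aside are called \emph{spare}. They are used through the following consequence of (\ref{neck}).
\begin{enumerate}
\item[(N)] At a neck of type $0$, the map $gR^j$ has the form of the right side of (\ref{neck}) on $U\times\text{core}$, with slope in $[4^{-K_n},1]$.
\end{enumerate}

Let $Y=2^{-K_n}\beta((y-y_0)/\eta_n)\,\partial_y$, and let $X$ be the pull-back of $Y$ by $D^{K_n}$. Then $X$ is supported in $(y_0-\sigma,y_0+\sigma)$ and equals $\partial_y$ on the core. We write $X^t,Y^t$ for the flows. The \emph{cheap maps} of the label are the maps
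\[
\gamma(u,y)=\big(u,\;p_{\lambda,y_0}X^{b(u)}p_{\lambda,y_0}^{-1}(y)\big)=\big(u,\;P^{-1}Y^{b(u)}P(y)\big),
\]
where $b$ is tame and compactly supported in $U$.

\begin{lem}\label{cheap}
If $g$ has a neck at time $j$ and $\gamma$ is a cheap map of its label, then $gR^j\gamma R^{-j}g^{-1}$ is the time-one map of a vector field parallel to the $y$-axis. The $C^r$ norm of this field is at most $2^{-K_n/2}$ for all $n\ge n(r)$.
\end{lem}

\begin{proof}
By (\ref{neck}) the field is $b(u-u_1)\,\mu2^{-K_n}\beta\big((y-y_1)/(\mu\eta_n)\big)\partial_y$. Its $C^r$ norm is at most $2^{-K_n}4^{rK_{n-1}}Q_{n+2}^{C_r}$, and $K_n=K_{n-1}^\kappa$.
\end{proof}

From now on the position and amplitude of a move may depend on $u$. Such a move is \emph{admissible} for the centre $y_0$ if its scale is a type, $x(u)$ and $\xi(u)$ are tame, $\xi$ vanishes outside $\frac34U$, and the range lies in the core wherever $\xi(u)\ne0$.

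\begin{lem}\label{three}
An admissible move of scale $\lambda$ is a product of three cheap maps with centre $y_0$, of types $0,\lambda,0$.
\end{lem}

\begin{proof}
Using cut-offs, choose a tame function $t$, compactly supported in $U$, with $t=x+\xi-y_0$ wherever $\xi\neq0$. Then
\[
M_\lambda(x,\xi)=X^{t}\,\big(p_{\lambda,y_0}X^{-2\xi}p_{\lambda,y_0}^{-1}\big)\,X^{2\xi-t}.
\]
Indeed, both sides are the identity where $\xi=0$. Elsewhere $X^tp_{\lambda,y_0}X^{-t}=p_{\lambda,x+\xi}$ and $X^{t-2\xi}p_{\lambda,y_0}X^{2\xi-t}=p_{\lambda,x-\xi}$, since $X=\partial_y$ on the core.
\end{proof}

The maps $P$ of the next stage can in turn be written with moves. Let $\sigma'=\sigma_{n+1}$ and recall that $K_{n+1}=Q_n$. For $\lambda=2^{-k}\sigma'/2$ and $D=p_{\sigma',y_0}$ we have $p_{\lambda,y_0}=D^kp_{\sigma'/2,y_0}D^{-k}$. By (M3) this gives:
\begin{enumerate}
\item[(W)] For each label of stage $n+1$ there is a word $\widehat P$ of at most $4Q_n$ moves, with scales $\sigma',\sigma'/2$ and ranges within $3\sigma'$ of $y_0$, such that $\widehat P=P$ on $(y_0-\sigma',y_0+\sigma')$.
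\end{enumerate}

\subsection{Towers}\label{towers}

\begin{prop}[Realization]\label{realize}
Suppose the \emph{levels} $R^j\Omega$, $|j|\le N$, are pairwise disjoint, and $g$ has necks at non-zero times $-N<j_1<\dots<j_k<N$. Let $\gamma_i$ be a cheap map for the $i$-th neck, compactly supported in $\Omega$, and let $G$ satisfy $\partial G=\gamma_k\cdots\gamma_1$. Define $H=R^jH_jR^{-j}$ on $R^j\Omega$ and $H=\id$ elsewhere, where
\[
H_j=\prod_{j_i<j}\gamma_i\quad(j\le0),\qquad H_j=\Big(\prod_{j_i\ge j}\gamma_i\Big)^{-1}\quad(j>0)
\]
and indices decrease from left to right. Then $g'=gHG$ satisfies $g'Rg'^{-1}=gRg^{-1}E$, where $E$ is the time-one map of a vector field obeying the bounds of Lemma \ref{cheap}.
\end{prop}

\begin{proof}
The map $R^{-1}H(R\,\partial G)H^{-1}$ is the identity off the levels. On level $0$ it is $H_1\,\partial G\,H_0^{-1}=\id$. On a level $j\neq0$ it is $R^jH_{j+1}H_j^{-1}R^{-j}$, and $H_{j+1}H_j^{-1}$ is $\gamma_i$ if $j=j_i$ and the identity otherwise. Hence $E=\prod_igR^{j_i}\gamma_iR^{-j_i}g^{-1}$, and the factors have disjoint supports.
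\end{proof}

We shall always obtain $g_{n+1}$ from $g_n$ in this way. We put
\[
h_n=g_n^{-1},\qquad T_n=g_nRh_n .
\]
Then $T_{n+1}=T_nE_n$, where the $E_n$ are time-one maps of fields whose $C^r$ norms are summable for every $r$. By Gronwall's inequality, \emph{$T_n$ converges in the $C^\infty$ topology to a diffeomorphism $T$.}

The new necks will lie on a thinner and taller tower. Let $S=Q_n^4$. By Dirichlet's theorem there is a moderate $q\ge1$ with
\begin{equation}\label{dirichlet}
q\alpha\equiv v\bmod\Z^d,\qquad |v|\le Q_n^{-6},\qquad\text{so that }|iv|\le2Q_n^{-2}\text{ for }|i|\le2S .
\end{equation}
If $\Omega$ contains a cube of side $1/Q_n$ and the levels $R^j\Omega$, $|j|\le N$, are disjoint, then $q>N$. The times $(i-1)q<j\le iq$ form the \emph{$i$-th block}.

Suppose the sets $R^j\Omega'$, $|j|\le2Sq$, are disjoint. A \emph{programme} is a sequence of diffeomorphisms $W_i$, compactly supported in $\Omega'$ and trivial for $|i|\ge2S$, such that each $W_{i+1}W_i^{-1}$ is a single move, possibly trivial. It defines a diffeomorphism $W$, equal to $R^jW_iR^{-j}$ on $R^j\Omega'$ for $j$ in the $i$-th block and to the identity elsewhere. Then
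\begin{equation}\label{dW}
\partial W=R^{iq}(W_{i+1}W_i^{-1})R^{-iq}\ \text{ on }\ \Omega'+iv\quad(|i|\le 2S),\qquad\partial W=\id\ \text{ elsewhere.}
\end{equation}
A programme \emph{writes} a word if, starting from the identity, it applies the moves of the word one by one and then undoes them in reverse order.

\section{The Generic Case}\label{secgeneric}

The following result does not distinguish between regular and irregular systems.

\begin{thm}\label{generic}
There is a residual set $\mathcal G\subseteq\T^2$ such that every $C^2$ diffeomorphism $T\in\Thom$ with $(\omega,\rho_T)\in\mathcal G$ is minimal. Moreover, there is a residual set $\mathcal A\subseteq\T^1$ such that $(\omega,\rho)\in\mathcal G$ whenever $\omega\in\mathcal A$ and $\rho$ is Diophantine.
\end{thm}

\begin{proof}
Let $\mathcal K_N$ be the set of $T\in\Thom$ with a lift such that $\widehat T_\theta(y)-y$ has $C^2$ norm at most $N$ and $\partial_y\widehat T_\theta\ge1/N$. Let $O_N$ be the interior of the set of vectors $(\omega,\rho)$ with the following property: for each $T\in\mathcal K_N$ with this rotation vector, every orbit meets every open ball of radius $2/N$. We claim that $O_N$ contains $(l/q,\rho)$ whenever $l/q$ is in lowest terms, $q>N$, and $\rho$ is irrational.

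Suppose not. Then there are $T_k\in\mathcal K_N$ with $(\omega_k,\rho_{T_k})\to(l/q,\rho)$, and orbit closures $M_k$ which miss balls of radius $2/N$. Passing to a subsequence, the lifts converge in $C^1$ and the $M_k$ converge in the Hausdorff metric. The limit map $T_\infty$ is a skew product over the rotation by $l/q$, and its fibre maps are diffeomorphisms with Lipschitz derivative. The limit set $M$ is $T_\infty$-invariant, meets every fibre, and misses a ball of radius $1/N$.

Let $r(\theta)\in\R$ be the rotation number of the lift of $T_\infty^q$ on the fibre over $\theta$. If $r(\theta)$ were irrational, Denjoy's Theorem would show that $M$ contains this fibre and hence all fibres over $\theta+\frac1q\Z$. These meet every ball of radius $1/N$. So the continuous function $r$ takes only rational values, and is constant. Therefore $|\widehat T^{qi}_{\infty,\theta}(y)-y-ir|\le1$ for all $i,\theta,y$. For fixed $i$ and large $k$ the same holds for $T_k$ with the bound $2$, so the rotation number of $\widehat T_k$ is within $2/(qi)$ of $r/q$. Hence $\rho=r/q\bmod1$. This contradiction proves the claim.

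Thus each $O_N$ is open and dense. Let $\mathcal G$ consist of the vectors which lie in infinitely many $O_N$. A $C^2$ diffeomorphism in $\Thom$ belongs to $\mathcal K_N$ for all large $N$, which gives the first assertion.

For the second, note that the Diophantine numbers are the increasing union of the compact sets $\mathcal D_N=\{\rho:\|k\rho\|\ge N^{-1}k^{-N}\ \forall k\ge1\}$. The set $\mathcal A_N=\{\omega:\{\omega\}\times\mathcal D_N\subseteq O_N\}$ is open by compactness, and dense by the claim. Take $\mathcal A=\bigcap_N\mathcal A_N$.
\end{proof}

\section{The Non-Fibred Case}\label{secwandering}

\begin{thm}\label{wandering}
Let $d\ge2$ and let $\alpha\in\R^d$ be non-Liouville. There are a $C^\infty$ diffeomorphism $T$ of $\T^d$, a continuous map $h$ homotopic to the identity, and an open cube $B$, such that $hT=Rh$ and $h(B)$ is a point. In particular the sets $T^j(B)$, $j\in\Z$, are pairwise disjoint.
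\end{thm}

\begin{proof}
By the Borel--Cantelli lemma, for almost every orthonormal frame there is $c'>0$ such that all coordinates of the shortest representative of $j\alpha\bmod\Z^d$ have modulus at least $c'|j|^{-\nu-2}$, for every $j\ne0$. We use the coordinates of such a frame.

Let $\Omega_n=(-4\sigma_n,4\sigma_n)^d$. We construct $g_n,\sigma_n,N_n$ with the following properties.
\begin{enumerate}
\item[(i)] The levels $R^j\Omega_n$, $|j|\le N_n$, are pairwise disjoint.
\item[(ii)] $g_n$ has a stock of necks over $(-\sigma_n,\sigma_n)^{d-1}$ at times $0<j\le N_n$. The list consists of all labels with centre $0$, in all $d$ directions.
\item[(iii)] $h_n(B)\subseteq[-1/Q_{n+1},1/Q_{n+1}]^d$.
\end{enumerate}

For $n=n_0$ take $\sigma_n=1/Q_n$, and let $N_n\le Q_{n-1}^3$ be the number of necks in a stock. Then (i) holds because $\kappa$ is large. On level $j\geq 1$ let $g_n=R^j\widetilde PR^{-j}$. Here $\widetilde P(u,y)=(u,y+\chi(u)(P(y)-y))$, the map $P$ belongs to the $j$-th label, and $\chi(u)=\prod_i\beta(u_i/2\sigma_n)$. Let $g_n=\id$ elsewhere, and let $B$ be the interior of the cube in (iii).

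Now suppose stage $n$ is given, and take $S,q,v$ from (\ref{dirichlet}). Choose a power of two $\sigma'=\sigma_{n+1}$, with $1/\sigma'$ moderate, such that all coordinates of $j\alpha$ exceed $100\sigma'$ in modulus for $0<|j|\le4Sq$. In particular $\sigma'\le Q_n^{-6}$. Put $\Omega'=\Omega_{n+1}$ and $N_{n+1}=Sq$. Then (i) holds at stage $n+1$.

We fade all moves by the factor $\prod_i\beta(u_i/2\sigma')$, so that the words from (W) are supported in $\Omega'$. Let $D_k$ be the move $M_{\sigma'}(-\sigma',\sigma')$ in the $k$-th direction, faded in this way. By (M3), the word $(D_1\cdots D_d)^{Q_n}$ acts on $[-0.9\sigma',0.9\sigma']^d$ as multiplication by $2^{-Q_n}$. Choose a programme which first writes the inverse of this word, timed so that
\[
W_0=(D_1\cdots D_d)^{-Q_n},
\]
and afterwards writes the words $\widehat P$ for all labels of a stock of stage $n+1$, in order. This takes $O(Q_n^3)$ blocks, so we may take $W_i=\id$ for $|i|\ge S$.

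By (\ref{dW}), $\partial W$ consists of one move in each cube $\Omega'+iv$. These cubes lie within $3Q_n^{-2}$ of the origin, and their projections to each axis are at least $90\sigma'$ apart. Hence all the moves with a given direction and scale combine into a single admissible move of stage $n$. So $\partial W$ is a product of $2d$ admissible moves, and by Lemma \ref{three} of $6d$ cheap maps. Apply Proposition \ref{realize} with $G=W$, keeping the last run of the stock spare, and put $g_{n+1}=g_nHW$. The map $H$ is the identity on level $0$ and on the levels of the spare necks.

It follows that $h_{n+1}(B)=W_0^{-1}h_n(B)=2^{-Q_n}h_n(B)$, which gives (iii).

To check (ii), take a block $i$ in which $W_i=\widehat P$ has been fully written. Let $j_0$ be the time of a spare neck of type $0$ in the same direction. The time $j=(i-1)q+j_0$ belongs to the $i$-th block. For $u\in(-\sigma',\sigma')^{d-1}$ and $y$ in the new window we get
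\[
g_{n+1}R^jP^{-1}(u,y)=g_nHR^j(u,y)=g_nR^{j_0}\big((u,y)+(i-1)v\big).
\]
By (N), this is a neck of stage $n+1$. The induction is complete.

Finally, $h_{n+1}=W^{-1}H^{-1}h_n$ and $|W|+|H|=O(\sigma_n)$. So $h_n$ converges uniformly to a map $h$ homotopic to the identity. The limit $T$ of the $T_n$ satisfies $hT=Rh$, and $h(B)=\{0\}$ by (iii). The sets $T^j(B)$ lie in the distinct fibres $h^{-1}(j\alpha)$.
\end{proof}

\section{The Regular Case}\label{secregular}

By Theorem \ref{known}, a smooth forced system without invariant strips has no wandering domains. We therefore aim for less, and collapse a box to a curve instead of a point.

\begin{thm}\label{regular}
Let $\omega$ be Diophantine and let $\rho$ be arbitrary. There is a regular $C^\infty$ diffeomorphism $T\in\Thom$ over the rotation by $\omega$, with $\rho_T=\rho$, which is not minimal. If $1,\omega,\rho$ are rationally independent, then $T$ has no invariant strip, is transitive, and is semi-conjugate but not conjugate to $R$.
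\end{thm}

\begin{proof}
The last sentence follows from the first and Theorem \ref{known}. All conjugacies below are fibred, $u=\theta$, and $\rho\in[0,1)$. Put
\[
m_n=2^{20n},\qquad\sigma_n=2^{-10}/m_n .
\]
At stage $n$ we have an interval $I_n$, centred at $0$ and of length at least $1/Q_n$. We also have two sets of \emph{walls} in $\T^1$: a translate $Z_n^-$ of $\frac1{m_n}\Z$, and $Z_n^+=Z_n^-+\frac1{2m_n}$. The \emph{$\pm$-centres} are the points of $\sigma_n\Z$ at distance at least $\frac1{8m_n}$ from $Z_n^\pm$. For a fixed open box $B=J\times J'$ with $|J|<1/4$, we require the following.
\begin{enumerate}
\item[(R1)] The intervals $I_n+j\omega$, $|j|\le N_n$, are pairwise disjoint.
\item[(R2)] For each sign, $g_n$ has a stock of necks over $I_n$ at times $0<\pm j\le N_n$. Its list consists of all $\pm$-centres with all types.
\item[(R3)] Over $I_n$, the set $R^{-j}h_n(B)$ lies within $\frac1{16m_n}$ of $Z_n^-$ if $-N_n\le j\le0$, and within $\frac1{16m_n}$ of $Z_n^+$ if $0<j\le N_n$.
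\item[(R4)] Any two points of the lifted set $h_n(B)\subseteq J\times\R$ satisfy $|y-y'|\le Q_n|\theta-\theta'|+1/Q_{n+1}$.
\end{enumerate}
For $n=n_0$ take $I_n=(-1/Q_n,1/Q_n)$. Install the necks as in the proof of Theorem \ref{wandering}, over the disjoint intervals $2I_n+j\omega$ with $|j|\le N_n\le Q_{n-1}^3$. Take $J$ outside these intervals, and $|J'|=1/Q_{n+1}$.

Suppose stage $n$ is given. We drop the index $n$ from $I,m,\sigma,Z^\pm$, and write $\ell=1/m_{n+1}=2^{-10}\sigma$. The first run of the negative stock and the last run of the positive stock are kept spare.

\step{Step 1: Realizing words without moving $h_n(B)$.}
Call a word a \emph{layer} if for each $\theta$ there are pairwise disjoint arcs of length at most $\ell$, such that the range of each move with $\xi(\theta)\neq0$ lies in one of them. Inverses and faded versions of layers are layers. A product of $k$ layers has displacement at most $k\ell$. The image of a point under it is not affected by fading moves positioned more than $(k+1)\ell$ away from that point.

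\smallskip
\emph{Claim. Suppose $\partial G=C$ is a product of seven layers, with $O(m_{n+1}\log Q_{n+3})$ moves in all. Suppose that their scales are types, their positions and amplitudes are tame, and their amplitudes vanish outside $\frac34I$. Then Proposition \ref{realize} applies with $\Omega=I\times\T^1$. The resulting $H$ satisfies $|H|\le1/m$, and it is the identity on $h_n(B)$ and on the levels of the spare necks.}
\smallskip

For a function $\chi:\T^1\to[0,1]$, let $C^\chi$ be the word obtained by fading each move by the value of $\chi$ at its position. Choose tame $\chi_\pm$ which vanish within $0.15/m$ of $Z^\pm$ and equal $1$ at distance at least $0.2/m$ from $Z^\pm$. Put
\[
C_-=C^{\chi_-},\qquad C_+=C^{\chi_+}(C^{\chi_+\chi_-})^{-1}.
\]
Then $C_+=CC_-^{-1}$. Indeed, on the $15\ell$-neighbourhood of any point, either $\chi_-\equiv1$ or $\chi_+\equiv1$. In the first case both sides fix the point. In the second they act on it by the same moves.

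Let $(\varphi_i)$ be a tame partition of unity on $\T^1$, with $\varphi_i$ supported within $0.6\sigma$ of the $i$-th point of $\sigma\Z$. Each move of $C_\pm$ telescopes as
\[
M_\lambda(x,\xi)=\prod_ip_{\lambda,x_i}p_{\lambda,x_{i-1}}^{-1},\qquad x_i=x-\xi+2\xi\,(\varphi_1+\dots+\varphi_i)(x),
\]
with indices decreasing from left to right. The $i$-th factor is a move with amplitude $\xi\varphi_i(x)$. Unless it is trivial for all $\theta$, the $i$-th point is a $\pm$-centre and the factor is admissible for it.

By Lemma \ref{three}, $C_\pm$ is thus a product of $O(m\,m_{n+1}\log Q_{n+3})<Q_{n-1}$ cheap maps with $\pm$-centres. Assign those of $C_-$ to the negative stock and those of $C_+$ to the positive stock. For $j\le0$ the map $H_j$ involves only factors of $C_-$, so it fixes the $\frac1{16m}$-neighbourhood of $Z^-$ pointwise. For $j>0$ the same holds with $Z^+$. Together with (R3) this proves the claim.

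\step{Step 2: A phase which follows the rotation.}
Let $\psi:\T^1\to[0,1]$ be tame, equal to $1$ on $\frac14I$ and supported in $\frac12I$. As $\omega$ is Diophantine, there is a moderate $L$ such that every orbit segment of length $L$ meets $\frac14I$. Put $w_0=1$ and, for $j>0$,
\[
w_j(\theta)=\prod_{i=0}^{j-1}\big(1-\psi(\theta+i\omega)\big),\qquad w_{-j}(\theta)=\prod_{i=1}^{j}\big(1-\psi(\theta-i\omega)\big).
\]
These functions are tame, and they vanish for $j\ge L$. Where $\psi(\theta)=0$ we have $w_j(\theta+\omega)=w_{j+1}(\theta)$ for all $j\in\Z$.

Take $S,q,v$ from (\ref{dirichlet}). Choose $I''=(-\epsilon_0,\epsilon_0)$, with $1/\epsilon_0$ moderate, such that the intervals $2I''+j\omega$, $|j|\le2Sq$, are disjoint. Then $I''+iq\omega\subseteq\frac14I$ for $|i|\le2S$. Let $\zeta:\T^1\to\R$ be tame, and equal on $I''+j\omega$ to $j\rho$ for $-2Sq\le j\le0$ and to $j\rho+\ell/2$ for $0<j\le2Sq$. Put
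\[
e(\theta)=(1-\psi(\theta))\rho+\psi(\theta)\zeta(\theta+\omega),\qquad z(\theta)=\sum_{j\ge0}w_{-j}(\theta)\,e(\theta-(j+1)\omega).
\]
The function $z$ is tame and satisfies
\begin{equation}\label{phase}
z(\theta+\omega)=(1-\psi(\theta))(z(\theta)+\rho)+\psi(\theta)\zeta(\theta+\omega).
\end{equation}
Since $\psi=1$ on $I''-2Sq\omega$ and on $I''$, induction on $j$ gives $z=\zeta$ on $I''+j\omega$ for $-2Sq<j\le2Sq$.

\step{Step 3: Two positions, one of which is always free.}
Let $\Sigma=\{(\theta,y-z(\theta)):(\theta,y)\in h_n(B)\}\subseteq J\times\R$. By (R4) there is a moderate $\Lambda\ge1$ such that any two points of $\Sigma$ satisfy
\begin{equation}\label{coarse}
|y-y'|\le\Lambda|\theta-\theta'|+1/Q_{n+1}.
\end{equation}
Let $\epsilon\le\epsilon_0/3$, with $1/\epsilon$ moderate, be fixed below, and put $I'=I_{n+1}=(-\epsilon,\epsilon)$. Note that $1/Q_{n+1}\le\epsilon/4$. For $a\in\R$ let $A(a)$ be the set of $\theta\in J$ over which $\Sigma$ comes within $\epsilon$ of $a+\ell\Z$. We want $a\in[0,0.1\ell]$ and $a'\in[0.5\ell,0.6\ell]$ such that
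\begin{enumerate}
\item[(F1)] $A(a)+j\omega$ is at distance at least $\epsilon$ from $A(a')$ for $|j|\le L$;
\item[(F2)] $A(a)$ does not meet $3I'+j\omega$ for $|j|\le2Sq+L$.
\end{enumerate}
By (\ref{coarse}), the values $a\bmod\ell$ for which $A(a)$ meets a given arc of length at most $6\epsilon$ lie in an arc of length $O(\Lambda\epsilon)$. Covering $\T^1$ by $O(1/\epsilon)$ arcs of length $\epsilon$, we see that (F1) excludes a set of pairs $(a,a')$ of area $O(L\Lambda^2\epsilon)$. Condition (F2) excludes area $O((Sq+L)\Lambda\epsilon)$. We fix $\epsilon$ so that the total is less than $\ell^2/100$, and choose a remaining pair. We also arrange that
\[
\Theta_n:=\bigcup_{|j|\le2Sq}(2I'+j\omega)
\]
has measure at most $Q_n^{-2}$.

By mollification there is a tame $f\ge0$ which equals $1$ on $A(a)$ and vanishes at distance at least $\epsilon$ from $A(a)$. Define the tame function
\[
c(\theta)=s\Big(\sum_{j\in\Z}w_j(\theta)f(\theta+j\omega)\Big).
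\]
By (F1), (F2) and the properties of the $w_j$,
\begin{equation}\label{control}
c=1\text{ on }A(a),\qquad c=0\text{ on }A(a')\cup\Theta_n,\qquad c(\theta+\omega)=c(\theta)\text{ if }\psi(\theta)=0 .
\end{equation}

\step{Step 4: Making $h_n(B)$ thinner.}
Let $\eta=\eta_{n+1}$ and $\delta=32\eta$. Lemma \ref{push} provides
\begin{itemize}
\item a word $\Phi^1$ in $(a+\delta,a'-\delta)$ which takes $a+2\delta$ to $a'-\delta-\eta$;
\item a word $\Phi^2$ in $(a',a+\ell-\delta)$ which takes $a+\ell-2\delta$ to $a'+\eta$;
\item a family $\Phi^3_c$ in $(a'-\ell+\eta,a')$ which for $c=1$ takes $a'-\delta$ to $a'-\ell+\eta+\delta$.
\end{itemize}
Repeat each of them with period $\ell$, which gives three layers, and put $F_c=\Phi^3_c\Phi^2\Phi^1$. Let $\Pi_1=[a+2\delta,a'-\delta]$ and $\Pi_2=[a',a+\ell-2\delta]$. The following statements, and their translates by $\ell\Z$, can be read off from the definitions.
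\begin{enumerate}
\item[(a)] $F_c(\Pi_1)=[-\eta,0]+\Phi^3_c(a'-\delta)$ and $F_c(\Pi_2)=[a',a'+\eta]$.
\item[(b)] $F_0$ maps $[a+2\delta,a+\ell-2\delta]$ onto $[a'-\delta-\eta,a'+\eta]$, and is the identity on $[a-\delta,a+\delta]$.
\item[(c)] $F_1$ maps $[a'-\ell,a'-\delta]$ onto an interval of length $\delta+\eta$.
\end{enumerate}
Define the fibred diffeomorphism $\FF(\theta,y)=\big(\theta,\;z(\theta)+F_{c(\theta)}(y-z(\theta))\big)$. We claim that there is a moderate $\Lambda'$ such that any two points of $\FF h_n(B)$ satisfy
\begin{equation}\label{thin}
|y-y'|\le\Lambda'|\theta-\theta'|+2\delta .
\end{equation}
Since $z$ is tame, it is enough to estimate $|F_{c(\theta)}(y)-F_{c(\theta')}(y')|$ for two points of $\Sigma$. If $|\theta-\theta'|\ge\epsilon/4\Lambda$, the bound follows from (\ref{coarse}) and $|F_c|\le3\ell$. Otherwise $|y-y'|\le\epsilon/2$, and there are three cases.

If the segment from $y$ to $y'$ meets $(a-2\delta,a+2\delta)+\ell\Z$, then $\theta,\theta'\in A(a)$. So $c=1$ at both points, and (c) applies. If it meets $(a'-\delta,a')+\ell\Z$, then $\theta,\theta'\in A(a')$. So $c=0$ at both points, and (b) applies. In the remaining case the segment lies in a translate of $\Pi_1$ or $\Pi_2$, and we use (a) and the tameness of $\theta\mapsto\Phi^3_{c(\theta)}(a'-\delta)$. This proves (\ref{thin}).

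Define the new walls by $Z_{n+1}^-=a'+\ell\Z$ and $Z_{n+1}^+=Z^-_{n+1}+\ell/2$. Over $\Theta_n$ we have $c=0$, and $\Sigma$ avoids the $\epsilon$-neighbourhood of $a+\ell\Z$ by (F2). Using (b) and $z=\zeta$, we obtain:
\begin{enumerate}
\item[(d)] Over $2I'$, the set $R^{-j}\FF h_n(B)$ lies within $2\delta$ of $Z^-_{n+1}$ for $-2Sq<j\le0$, and within $2\delta$ of $Z_{n+1}^+$ for $0<j\le2Sq$.
\end{enumerate}

\step{Step 5: The new necks.}
Consider a label of stage $n+1$ whose centre $y_0$ is a $\pm$-centre. Let $V$ be the component of the complement of the closed $\frac\ell{16}$-neighbourhood of $Z_{n+1}^\pm$ which contains $y_0$. It contains one point $y_1$ of $Z_{n+1}^\pm+(a-a')$. Lemma \ref{push} gives a word $\Phi$ in $V$ which acts on the window as the translation by $y_1-y_0$. The word $\Phi\widehat P$ has $O(Q_n)$ moves, all with ranges in $V$. Fade them by the factor $\beta(\theta/2\epsilon)$.

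Let $\Omega'=2I'\times\T^1$. Choose a programme which writes these words for a negative stock in the blocks $-S<i<0$, and for a positive stock in the blocks $1<i<S$. Let $W_i=\id$ for all other $i$. There is enough room, as only $O(m_{n+1}Q_n^3)$ blocks are needed. We have $|W|\le\ell$, and by (d) the map $W$ fixes $\FF h_n(B)$ pointwise.

Put $G=\FF^{-1}W$. Then
\[
\partial G=(R^{-1}\FF R)^{-1}\;\partial W\;\FF .
\]
By (\ref{dW}), $\partial W$ is supported over $\frac14I$, and for each $\theta$ it consists of at most one move. Combining the moves of equal scale, we can write it as a layer of $O(\log Q_{n+3})$ moves with tame positions and amplitudes.

The map $R^{-1}\FF R$ is the same word as $\FF$, with $z(\theta)$ and $c(\theta)$ replaced by $z(\theta+\omega)-\rho$ and $c(\theta+\omega)$. By (\ref{phase}) and (\ref{control}), the two words agree move by move outside $\frac12I$. We may therefore fade both by a tame function of $\theta$ which equals $1$ on $\frac12I$ and vanishes outside $\frac34I$, without changing the product. All scales lie between $\eta/4$ and $\ell$, so they are types of stage $n$. Thus the Claim applies. We put
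\[
g_{n+1}=g_nH\FF^{-1}W,\qquad N_{n+1}=Sq .
\]

Property (R1) holds by the choice of $I''$. Since $h_{n+1}(B)=W^{-1}\FF H^{-1}h_n(B)=\FF h_n(B)$, (R3) follows from (d) and (R4) from (\ref{thin}).

For (R2), take a block $i$ in which $W_i=\Phi\widehat P$ has been fully written. The point $y_1$ is at distance at least $\frac1{4m}$ from one of the sets $Z^\pm$. So the corresponding old stock has a spare neck of type $0$ whose centre is within $\sigma/2$ of $y_1$. Let $j_0$ be its time. Put $i'=i$ if $j_0<0$ and $i'=i-1$ if $j_0>0$, so that $j=i'q+j_0$ lies in the $i$-th block.

For $\theta\in I'$ and $y$ in the new window, $W_iP^{-1}(\theta,y)=(\theta,y-y_0+y_1)$. The image of this point under $R^j$ is fixed by $\FF$, by (b) and because $z=\zeta$ and $c=0$ there. It is fixed by $H$ as well, because it lies on the level of a spare neck. Hence
\[
g_{n+1}R^jP^{-1}(\theta,y)=g_nR^{j_0}\big((\theta,y-y_0+y_1)+i'v\big),
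\]
and by (N) this is a neck of stage $n+1$. The induction is complete.

\step{Step 6: The limit.}
The $T_n$ converge to a $C^\infty$ diffeomorphism $T\in\Thom$. We have
\[
|h_{n+1}-h_n|\le|H|+|\FF|+|W|\le2/m_n ,
\]
so the displacements $|g_n|=|h_n|$ are bounded. The deviations of $T_n^k=g_nR^kh_n$ from $R^k$ are therefore bounded uniformly in $n$ and $k$. So $T$ is regular and $\rho_T=\rho$.

The image $\mu_n$ of Lebesgue measure under $g_n$ is $T_n$-invariant, and $\mu_n(B)\le1/Q_{n+1}$ by (R4). Any weak limit point of the $\mu_n$ is a $T$-invariant probability measure which gives the open set $B$ mass zero. Its support is a proper compact invariant set.
\end{proof}

\section{The Irregular Case}\label{secirregular}

So far the blocks $S<i<2S$ have not been used. They leave room to destroy the bound on the deviations.

\begin{thm}\label{irregular}
Let $\omega$ be Diophantine and let $\rho$ be arbitrary. There is an irregular $C^\infty$ diffeomorphism $T\in\Thom$ over the rotation by $\omega$, with $\rho_T=\rho$, which is transitive but not minimal.
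\end{thm}

\begin{proof}
Repeat the construction of Section \ref{secregular} with one addition in Step 5. Let $b_n=2^{8n}$. By (M2), the word formed by the successive moves $M_{\ell/4}(k\ell/32,\ell/32)$, $0\le k<32b_nm_{n+1}$, has a lift which takes $0$ to $b_n$. Fade it by $\beta(\theta/2\epsilon)$ and let the programme write it in the blocks $S<i<2S$. Denote the resulting additional factor of $W$ by $W^*$.

The map $\partial W$ is still a layer as in Step 5, so the Claim applies. Properties (R1)--(R3) concern only times $|j|\le Sq$ and are unaffected. We now have $h_{n+1}(B)=(W^*)^{-1}\FF h_n(B)$. The new word has $2^{28n+25}$ moves. So for $\kappa>2^{28}$, (M1) shows that the lift of $(W^*)^{-1}$ has a moderate Lipschitz constant. Hence (R4) still follows from (\ref{thin}). As before we obtain a non-minimal $C^\infty$ limit $T$, and $\rho_T=\rho$ by continuity of the rotation number.

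It remains to see that $T$ is irregular. Write the lift of $h_k$ as $(\theta,y+\Delta_k(\theta,y))$. Then
\begin{equation}\label{deviation}
\widehat T^j_{k,\theta}(y)-y-j\rho=\Delta_k(\theta,y)-\Delta_k\big(T_k^j(\theta,y)\big).
\end{equation}
Since each move has displacement at most $1/m_{k+1}$, we have $|\Delta_{k+1}-\Delta_k|\le33b_k$ everywhere. Over points outside $\Theta_k$ we have $|\Delta_{k+1}-\Delta_k|\le2/m_k$.

Fix $n$, and let $j_n$ be a time in the block where the new word of step $n$ has been fully written. The sets $\Theta_k$, $k>n$, have total measure at most $2Q_{n+1}^{-2}$. So there is $\theta\in I_{n+1}$ such that neither $\theta$ nor $\theta+j_n\omega$ lies in any of them.

Step $n$ changes $\Delta$ by $O(1)$ over $\theta$ and by $-b_n+O(1)$ over $\theta+j_n\omega$. Over each of these two points, the earlier steps contribute at most $\sum_{k<n}33b_k\le b_n/6$ and the later steps contribute $O(1)$. By (\ref{deviation}), the deviation of $T_k$ at time $j_n$ over $\theta$ is at least $b_n/2$ for all $k>n$, provided $n$ is large. Letting $k\to\infty$, the same holds for $T$. So $T$ is irregular, and it is transitive by Theorem \ref{known}.
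\end{proof}

For $C^\infty$ diffeomorphisms in $\Thom$ without invariant strips, the classification of \cite{JS} now takes the following form.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & regular & irregular\\
\hline
$(\omega,\rho_T)\in\mathcal G$ & semi-conjugate to $R$, & always minimal\\
(a residual set) & always minimal & \\
\hline
$\omega$ Diophantine & semi-conjugate to $R$ and transitive, & transitive,\\
(a set of full measure) & not always minimal & not always minimal\\
\hline
\end{tabular}
\end{center}

Several problems are not resolved by our arguments.

\begin{questions}\label{questions}
\mbox{}
\begin{enumerate}
\item[(a)] Are there non-minimal systems without invariant strips which are real-analytic, or which come from $\mathrm{SL}(2,\R)$-cocycles? Both cases were raised in \cite{BCJL}.
\item[(b)] Theorem \ref{generic} shows that an arithmetic hypothesis is necessary in Theorems \ref{regular} and \ref{irregular}. What is the optimal one? Is any needed in Theorem \ref{wandering}?
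\item[(c)] In Theorem \ref{wandering}, can $h$ be chosen with only countably many non-trivial fibres, as in the definition of Denjoy type in \cite{NS}?
\end{enumerate}
\end{questions}

\end{document}
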